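# Dynamics of real polynomials: parapuzzle and SBR measures

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In [L1] Lyubich carried the geometry of the quadratic puzzle over to the parameter plane. With Martens and Nowicki [MN], he deduced that almost every real quadratic polynomial has an SBR measure. In this paper we obtain the corresponding results for any number of critical points.

Let $\mathcal P_d\subset\mathbb R^{d+1}$ be the open set of real polynomials of degree $d\ge2$ whose critical points are real and simple. An open interval $Y$ is *nice* if the orbit of $\partial Y$ avoids $Y$. A small interval around a critical point $c$ is *symmetric* if its endpoints have the same image. For a nice interval $Y\ni c$, let $\mathcal LY$ be the domain of first return to $Y$ that contains $c$. It is empty if $c$ does not return.

**Theorem A.** *For Lebesgue almost every $f\in\mathcal P_d$, each critical point $c$ either is attracted to an attracting cycle or to $\infty$, or has decaying geometry: $|\mathcal LY|/|Y|\to0$ as the symmetric nice interval $Y$ shrinks to $c$. In particular, infinitely renormalizable polynomials have measure zero in every degree.*

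The *basin* of an invariant probability measure $\mu$ consists of the points $x$ for which $\frac1n\sum_{k<n}\delta_{f^kx}\to\mu$. The measure is *SBR* if its basin has positive length. Our main goal is the following consequence of Theorem A.

**Theorem B.** *Lebesgue almost every $f\in\mathcal P_d$ has finitely many SBR measures on $\mathbb R$. Each of them is either carried by an attracting cycle or absolutely continuous. Their basins cover almost all real points with bounded orbit.*

These properties are invariant under affine conjugacy, so we obtain:

**Corollary.** *The same holds for almost every polynomial self-map of an interval that preserves the boundary and has all its critical points inside.*

For these families, this is the part of Palis's conjecture [P] concerning existence and finiteness of SBR measures. We do not treat non-real critical points, and we do not prove the Collet–Eckmann condition or stochastic stability.

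For $d=2$ the results are due to Lyubich [L1, L3]. They were extended to other unimodal families in [ALM, AM, BSS, ALS, C]. Much less was known for several critical points. Hyperbolic maps are dense [KSS1, KSS2]. Almost every summable polynomial is Collet–Eckmann [GS]. Smania [Sm] proved that solenoids of *bounded* type have measure zero in generic analytic families and in the cubic family.

The method of [L1] rests on the quasi-conformality of holomorphic motions, which is special to codimension one. We replace it by a statement about volume: parapuzzle pieces may be very eccentric, but they have natural coordinates whose *Jacobian* has controlled distortion (Theorem 5.5). Behind it is a linear estimate, uniform over all scales and all combinatorics. It says that a local perturbation of $f$ is infinitesimally conjugate to a polynomial one, by a conjugacy that is exponentially small at larger scales.

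The push-forward of quadratic differentials that we use comes from the transversality theory of Thurston, Epstein, Tsujii and Levin [E, T, Le]. The exponential decay is akin to McMullen's inflexibility [Mc].

Known results are collected in §2. In §3 we construct nests of puzzle pieces. The linear estimate is proved in §4 and transferred to the parameter space in §5. Theorems A and B are derived in §6.

## 2. Background

### 2.1. Notations and terminology

The constants $C,c>0$ and $\sigma<1$ never depend on the depth of a nest. *Definite* means bounded below by such a constant.

An interval $J$ is $\xi$-*well inside* $Y$ if both components of $Y\setminus J$ have length at least $\xi|J|$. We say *well inside* when $\xi$ is definite, and *deep inside* when $\xi$ is as large as we need. A *pullback* of $Y$ is a component of $f^{-m}Y$. Its *order* is the number of intervals in the corresponding chain, other than $Y$, that contain a critical point. First entry domains of a nice interval have order less than $d$.

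The *lens* $D(Y)$ is bounded by the two circular arcs meeting $Y$ at its endpoints at angle $\pi/4$. A *box* is a hyperbolic disc of fixed radius in $\mathbb C\setminus\mathbb R$. We write $y=|\operatorname{Im}z|$. All complex objects are symmetric with respect to $\mathbb R$.

### 2.2. Real bounds

Maps in $\mathcal P_d$ have negative Schwarzian derivative and real critical values. We freely use the Koebe and Minimum Principles, Mañé's hyperbolicity theorem, the absence of wandering intervals, and the following facts [MS].

- The inverse of a diffeomorphic iterate $J\to Y$ is univalent on $\mathbb C\setminus(\mathbb R\setminus Y)$ and maps $D(Y)$ into $D(J)$.
- Pullbacks of order $\le\nu$ preserve "well inside" and "deep inside". If a set $A$ lies in an interval well inside $Y$, its preimage in such a pullback has relative measure at most $C(|A|/|Y|)^{2^{-\nu}}$.
- The multipliers of the real repelling cycles of a given map are bounded away from $\pm1$.

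**Macroscopic Koebe Lemma** [SV, CL]. *Let $V\subset Y$ be nice intervals, where $Y$ is a small neighborhood of a critical point in the Julia set. If $V$ is $\xi$-well inside $Y$, then every pullback of $V$ is $\xi'$-well inside the entry domain of $Y$ that contains it. Here $\xi'=\xi'(\xi)>0$, and $\xi'\to\infty$ as $\xi\to\infty$.*

We refer to this lemma as (MK).

### 2.3. Complex bounds and rigidity

These results are needed only in §6.4. A *box mapping* $F:U\to V$ is a holomorphic map between finite unions of disjoint Jordan discs. Each component of $U$ is either a component of $V$ or compactly contained in $V$, and is mapped properly onto a component of $V$.

A *child* of a nice interval is a pullback of order one containing a critical point. A recurrent critical point $c$ is *persistently recurrent* if nice intervals around the critical points of $\omega(c)$ have finitely many children meeting $\omega(c)$.

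**Complex Bounds** [CST, Theorem 1.1]. *Let $c$ be persistently recurrent. There are $\rho>0$ and arbitrarily small nice intervals $Y\ni c$ with the following property.*

- *In the finitely renormalizable case, take $Y$ and its landing domains containing the critical points of $\omega(c)$. The first return map to their union, restricted to the domains meeting $\omega(c)$, extends to a box mapping with at most one critical point per branch. The components of $V$ have $\rho$-bounded shape, and contain their return domains meeting $\omega(c)$ with modulus at least $\rho$.*
- *In the infinitely renormalizable case, $Y$ is periodic and its return map has a polynomial-like extension of modulus at least $\rho$.*

**Rigidity Theorem** [KSS1, KSS2, Sh]. *Consider two real box mappings whose critical points are real, simple and non-escaping, and whose cycles are repelling. If they have the same combinatorics, then a quasi-conformal map of $V\setminus U$ conjugating them on the boundary extends to a quasi-conformal conjugacy. Their filled Julia sets carry no invariant line fields.*

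### 2.4. Localization

We discard the null set of maps with a neutral cycle or a preperiodic critical point. Fix a remaining map $f_*$. Let $c_1,\dots,c_b$ be its *free* critical points, those not attracted to an attracting cycle or to $\infty$, and put $v_j=f(c_j)$. If $b=0$ the map is hyperbolic, so let $b\ge1$.

Let $E$ be the set of maps in a small neighborhood of $f_*$ whose only attracting cycles are those inherited from $f_*$. Countably many such sets cover almost all non-hyperbolic maps, so it suffices to prove the theorems on $E$. We argue by contradiction, and may therefore replace $E$ by any subset of positive measure. In particular, the constants of §2.2 are uniform on $E$.

Fix open *traps* $T_0\Subset T$, compactly contained in the basins, with $fT\Subset T_0$. They contain $\infty$, the attracting cycles and the non-free critical points. Choose a smooth family of diffeomorphisms $\pi_f$ of the real trap that conjugates $f_*$ to $f$ near $\overline{T\setminus T_0}$. It is used to continue the points of the basins as $f$ varies.

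## 3. Puzzle combinatorics

### 3.1. Nests

A *nice set* is a union $I=\bigcup I_j$ of small symmetric intervals $I_j\ni c_j$ such that the orbit of $\partial I$ avoids $I$. The first landing map $L$ sends each *landing domain* diffeomorphically onto a component of $I$. The return map to $I$ is $L\circ f$.

Let $I^{k+1}\subset I^k$ be nice sets. A *gate* of this step is a cycle of return branches of $I^k$ whose composition has the form
$$G(x)=x+\delta+x^2u(x),\qquad 0<\delta\le\delta_0 .$$
Here the affine coordinate $x$ gives the component of $I^k$ length one, and $u\asymp1$ is holomorphic in a definite disc. We require that the almost periodic orbit of $0$ visit $I^k$ at a definite distance from $\partial I^k\cup I^{k+1}$, and that the orbit of $\partial I^{k+1}$ pass through the gate.

The non-real fixed point $\zeta$ of $G$ near $0$ is the *ghost* of the gate. The *length* of the gate is $N=|G'(\zeta)-1|^{-1}\asymp\delta^{-1/2}$.

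A *nest* of depth $n$ is a sequence of nice sets $I^1\supset\dots\supset I^n$ with the following properties, for fixed $p,\tau>0$.

**(N1)** $|I_j^{k+1}|\ge c|I_j^k|$ and $|I_j^{k+p}|\le\frac12|I_j^k|$ for all $j$.

**(N2)** The landing maps of $I^k$ extend diffeomorphically over $(1+\tau)I^k$. The landing domains of $I^{k+p}$ are well inside those of $I^k$.

**(N3)** Each step has at most one gate. Along an orbit of the return map to $I^k$ that avoids $I^{k+1}$, the derivative after $m$ returns is at least $c\sigma^{-m}$, where a stay in the gate, followed to its exit, counts as one return. The same holds for orbits in the *collar* $I^k\setminus(1-\tau)I^k$.

By (N2) and niceness, a landing domain of $I^{k+i}$ in $I^k_j$ has length $O(\sigma^i|I_j^k|)$. A landing domain of $I^{k+i}$ within distance $O(|I_j^k|^2)$ of $v_j$ has length $O(\sigma^i|I_j^k|^2)$.

### 3.2. Construction of nests

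**Lemma 3.1.** *Every $f\in E$ has an infinite nest, with uniform constants.*

*Proof.* Start with two nice sets with preperiodic boundary, one well inside the other. Let $I$ be the current set. We assume inductively that it is well inside an earlier set $\hat I$, with $|I_j|\ge c_0|\hat I_j|$. The constant $c_0$ will be found independently of a small number $\kappa=\kappa(c_0)$.

The *depth* of $x\in I_j$ is its distance to $\partial I_j$ divided by $|I_j|/2$. The *shell* of $I_j$ consists of the points of depth in $[\kappa,1/2]$. We identify symmetric points and think of $I_j$ as its left half.

*Steps of the first kind.* If the shell of $I_j$ contains a point that never returns to $I$, we make it the new boundary point of $I_j$.

Otherwise the shell lies in the domain of a single return branch $g_j$, with values in some $I_k$, and we write $j\to k$. The *outer lap* of $g_j$ is its interval of monotonicity containing the shell. Following the arrows from any $j$, we reach either a step of the first kind or a cycle.

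*Bounds for a cycle.* The gaps between $\partial I$ and the outer laps are nice intervals of relative length at most $\kappa$. By (MK), their pullbacks are small too. So there is an orbit $X$ near the boundary that follows the outer laps three times around the cycle.

The components on the cycle and the iterates of the corresponding landing domains are disjoint. Take the shortest of these intervals and double it. The result contains a bounded number of points of $X$. Since $f$ is injective on $X$, its pullbacks along two turns of the cycle each contain a bounded number of our intervals. They therefore have bounded intersection multiplicity and bounded order. Whenever we come to a component $I_j$, the pulled back space exceeds the gap $\kappa$, so we obtain space on both sides of $I_j$ and can continue.

Thus the landing maps of the cycle extend with bounded order over definite neighborhoods. In normalized coordinates this gives
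$$|g_j'(x)|\le C|x-c_j|,\tag{3.1}$$
with $C$ independent of $c_0$ and $\kappa$. These maps also have definite Koebe space, depending on $c_0$. Indeed, a fold of the extension is separated from the landing orbit by half a component of $I$, whose image under a map of bounded order is not small. So the composition $G$ of the outer laps lies in a compact family. Fix a small definite depth $\kappa_1\gg\kappa$.

*Steps of the second kind.* Suppose $G$ has no fixed point up to depth $\kappa_1$. By the Minimum Principle, a limit of such maps has at most one fixed point inside this range, and that point is a non-degenerate saddle-node. Pull an endpoint of $I$ back around the cycle until it reaches a definite depth at which $G$ moves points by a definite amount. The last preimages bound the new components. If the displacement drops below $\delta_0$ on the way, we have passed a gate.

*Steps of the third kind.* Suppose $G$ has a fixed point $q$ in this range. It is repelling. Regard the $g_j$ as continuous maps between left halves, sending points outside their domains to the endpoint. By the Intermediate Value Theorem, their composition has a first fixed point $q'>q$. It is repelling too, so by (3.1) its orbit stays at a definite distance from the critical points. Some point between $q$ and $q'$ is mapped to a critical point, so this orbit also has definite depth. It bounds the new components.

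Every step produces a nice set. Each changed component decreases by a definite amount, and by a factor bounded independently of $c_0$ and $\kappa$.

*Rounds.* For $j=1,\dots,b$ in turn, perform the steps reached from $j$ until $I_j$ is at most half of what it was at the start of the round. If $i\to k$ and $I_i$ has decreased by a bounded factor, then so has $I_k$. Otherwise (MK) would make the return domain containing the shell of $I_i$ small. Chains of arrows have length at most $b$, so during a round all components decrease by a bounded factor, independent of $\kappa$.

Taking for $\hat I$ the set at the start of the previous round, we obtain $c_0$. The number of steps in a round is then bounded. This proves (N1). The second part of (N2) follows from (MK).

*Boundary orbits.* Suppose $I_k$ was last changed no earlier than $I_j$. By construction, the orbit of $\partial I_j$ enters a definite neighborhood of $I_k$ only by hitting $\partial I_k$, and only if the two components were changed together.

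Consider a cycle of return branches whose domains are all very close to $\partial I$ relative to their size. Start from its most recently changed component and go backwards. We find that boundary is mapped to boundary all the way around. So such a cycle runs along a periodic orbit of boundary points, whose multiplier is definitely greater than one.

In particular, in steps of the second and third kinds the displacement of $G$ at the boundary is zero or definite. Hence gates are away from $\partial I$. In a step of the third kind, the Minimum Principle then shows that outside the new set the displacement is definite except near $q$.

*Expansion and Koebe space.* Outside the new set, follow each orbit through the outer laps and one more return. The passage through the outer laps has bounded distortion, and is uniformly expanding apart from the gate. The induced branches are diffeomorphisms onto whole components, so they expand the Poincaré metric of $I$. They do so by a definite factor unless the domain is very close to $\partial I$, and long runs of such branches follow a repelling boundary cycle. This gives (N3). The same argument applies to a thin collar, where every branch is either tiny or very close to the boundary.

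Immediately after a component is changed, the landing maps onto it extend over a definite neighborhood inside the old component. This is because only diffeomorphic return branches and outer laps occur outside the new set. At each later step this neighborhood shrinks by a bounded factor, by (N3). Its pullbacks can cross the boundaries only of components changed at the same time or later. So every constant in the last two paragraphs is derived from absolute ones in at most $p$ steps. This completes (N2). ∎

All the inequalities above are imposed with some margin. Hence a step chosen for one map of $E$ is also valid for maps with a nearby return map, and the construction can be continued from it. In §6.1 each step is perturbed in this way only once. "Nest" always refers to the outcome of this construction.

### 3.3. Lenses and low orbits

Fix a nest of depth $n$. Pull the lenses $D(I^k_j)$ back by the real landing branches, and let $\mathcal D_k$ be the union of the resulting lenses. Put $\mathcal D_0=\mathbb C$ and $\mathcal D_{n+1}=\emptyset$. These sets decrease. The *layers* are $\Lambda_k=\mathcal D_k\setminus\mathcal D_{k+1}$, and $\ell(z)=k$ on $\Lambda_k$. By (N2), $\ell$ is coarsely Lipschitz in the hyperbolic metric.

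Let $k(z)$ be the largest $k$ with $|z-c_j|\le|I_j^k|$ for some $j$, or $0$ if there is none. Put
$$\theta(z)=y/\min_j|z-c_j| .$$
Then $k(z)-C\le\ell(z)\le k(z)+C\log(2/\theta)$. A point is *low* if $\theta\le\theta_0$, where $\theta_0$ is small, and *high* otherwise. Points of $T_0$ never leave $T_0$ and will be ignored.

Near a gate put $h(z)=y/|z-\bar\zeta|^2\asymp y/(\delta+|z|^2)$, with $z$ and $\zeta$ in the upper half-plane. In the layer of the gate, let $\omega(z)=y^{-2}$ where $h\ge1$, and spread $\omega$ around the cycle and to the lenses by pullback. Elsewhere let $\omega=1$.

An orbit can enter $\mathcal D_k$ only through a non-real preimage of a lens, or through the preimage around $c_j$ of a lens containing $v_j$. The entering points are high, apart from a cusp between two tangent arcs that may occur at $\partial I^k$. This cusp has bounded hyperbolic area.

**Lemma 3.2.** *Consider a segment of orbit consisting of low points, which meets $D(I^n)$ only over the collar.*

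(a) *The function $\ell$ never rises by more than $C$.*

(b) *While in one layer, the orbit visits a box $Q$ at most $C\sup_Q\omega$ times. Small hyperbolic neighborhoods of the ghosts and of their pullbacks are excluded here.*

(c) *Suppose the orbit avoids the regions $h\ge H$. Sum $\theta^{3/2}$ over its points in one layer, using $\theta^{1/2}$ over the collar of $I^n$. The sum is at most $C(H)\theta_0^{1/4}$.*

(d) *If the orbit is periodic and non-real, it is the orbit of a ghost.*

*Proof.* A low point in a cusp follows the real orbit of $\partial I^k$ until it becomes high. This gives (a).

A box meets boundedly many lenses of a given level. The iterates $J_m$ of a landing domain are disjoint, so by the remark after (N3),
$$\sum_m\big(|J_m|/\operatorname{dist}(J_m,\{c_j\})\big)^{5/4}\le C .$$
It therefore suffices to consider the returns to $D(I^k)$. Away from the gate their heights grow exponentially, by (N3) and the Koebe Theorem. In $\Lambda_0$ we use Mañé's theorem instead.

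In the gate, $h(Gz)/h(z)$ is the distortion of a cross-ratio of $z,\bar z,\zeta,\bar\zeta$. Since $SG\asymp-1$,
$$\log h(Gz)-\log h(z)\asymp-|z-\zeta|^2 .$$
So one stay in the gate visits a box $O(y^{-2})$ times, and the only periodic point there is $\zeta$.

If $h\le H$, the orbit moves almost horizontally and $h$ changes by a bounded factor until the exit. It visits each box boundedly often, and $\sum\theta\le C(H)$. In particular, an orbit that ever has $h\ge1$ exits at a definite height, where it is high. The assertions follow. ∎

## 4. Infinitesimal straightening

In this section $f$ is any map with a nest of depth $n$. It need not belong to $E$.

### 4.1. Flux of a quadratic differential

Let $\Phi$ be an integrable quadratic differential, holomorphic on $\mathbb C\setminus(\mathbb R\setminus I^n)$, and let $\nabla\Phi=\Phi-f_*\Phi$. We think of $|\Phi|$ as mass transported by $f$, and use the following quantities.

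- $\mathrm{Loss}$ is the measure $f_*|\Phi|-|f_*\Phi|$. Near each $c_j$ we add to it $|\Phi|+|\iota^*\Phi|-|\Phi+\iota^*\Phi|$, where $\iota$ is the local involution with $f\circ\iota=f$.
- $\mathrm{In}_k$ and $\mathrm{Out}_k$ are the masses of the points that enter and leave $\mathcal D_k$ in one step.
- $S_k=\int_{\mathcal D_k}|\nabla\Phi|$.
- $m_k$ is the mass of the high points in $\Lambda_k$ for $k<n$, and $m_n=0$.
- $A_k=\sup_{\Lambda_k}y^2|\Phi|/\omega$.

**Lemma 4.1.** *With constants independent of the lengths of the gates,*
$$\mathrm{Loss}(\mathcal D_k)+\mathrm{Out}_k\le C(\mathrm{In}_k+S_k),\tag{4.1}$$
$$\mathrm{In}_k\le C\sum_{i\le k+C}\sigma^{k-i}A_i,\tag{4.2}$$
$$A_k\le C\sum_{|i-k|\le C}(m_i+\mathrm{In}_i+S_i).\tag{4.3}$$

*Proof.* For (4.1), integrate $|\Phi|\le|f_*\Phi|+|\nabla\Phi|$ over $\mathcal D_k$. The part of the loss involving $\iota$ is dominated by the first part when the image lies in $\mathcal D_k$, and by $\mathrm{Out}_k$ when it does not.

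At the scale of $I^i$, the points entering $\mathcal D_k$ occupy a proportion $O(\sigma^{k-i})$ of the high region. Together with the cusps, this gives (4.2).

For (4.3) with $k<n$, iterate the inequality $|\Phi|\le f_*|\Phi|+|\nabla\Phi|$ inside the low part of $\Lambda_k$. The mass of a box is at most the number of visits to it, times the total mass that enters this part or is created in it. That total is at most $\mathrm{In}_k+\mathrm{Out}_{k+1}+m_k+S_k$. Now apply Lemma 3.2(b) and the mean value inequality. Near the ghosts use the Maximum Principle.

Let $k=n$. The circle with diameter $I_j^n$ lies in the preceding layers, and $\Phi$ is holomorphic inside it. So the Maximum Principle bounds $\Phi$ in $D(I^n)$. A box in any other lens of $\mathcal D_n$ carries at most the mass of its image in $D(I^n)$, plus $\mathrm{Loss}(\mathcal D_n)+S_n$. ∎

### 4.2. Mass cannot circulate without loss

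**Lemma 4.2.** *There is $\epsilon_0>0$, independent of the lengths of the gates, such that*
$$A_k\le C\sum_ie^{-\epsilon_0|i-k|}\big(\mathrm{Loss}(\Lambda_i)+S_i\big).$$

*Proof.* Pass to the index maximizing $e^{-\epsilon_0|i-k|}A_i$. It then suffices to bound $A_k$ by $C\sum_{|i-k|\le C}(\mathrm{Loss}(\Lambda_i)+S_i)$ when $A_i\le e^{\epsilon_0|i-k|}A_k$ for all $i$.

If this fails, there is a sequence of examples with $A_k=1$ and $\epsilon_0\to0$, in which $\mathrm{Loss}(\Lambda_{k+i})+S_{k+i}\to0$ for each $i$. We pass to subsequences freely.

If $k$ is bounded, the mass of a wandering open set in the basin of $\infty$ tends to zero. Hence $\Phi\to0$ on compact sets off $\mathbb R\cup T_0$, contrary to (4.3).

So let $k\to\infty$, and renumber the levels so that $k=0$. Rescale each $I_j^0$ to unit size, with $c_j=0$. We obtain limits $\Phi_j$, holomorphic off $\mathbb R$, with
$$|\Phi_j(z)|\le C(1+|z|)^2y^{-4}.\tag{4.4}$$
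They are even, since the loss vanishes. The limiting fluxes satisfy $\mathrm{Out}_i\le C\,\mathrm{In}_i\le C$. Call $j$ *live* if $\Phi_j\not\equiv0$. By (4.3) and dominated convergence, some $j$ is live.

An entire function satisfying (4.4) vanishes. So there is $i_0$ such that

$(*)$ *for $i\le i_0$, no live $\Phi_l$ extends holomorphically across $I_l^i$.*

All levels considered below are at most $i_0$.

A *visible branch* $j\to l$ of level $i$ is a limit $F$ of maps $L\circ f$, where $L:J\to I_l^i$ is a landing branch. We require $J$ to have definite length and bounded distance from $v_j$, at the scale $|I_j^0|^2$. The side of $v_j$ not covered by $f(I_j)$ is the *far side*. Lenses of invisible branches have area tending to zero, so only visible branches contribute to $\mathrm{In}_i$.

Push $\Phi$ forward along one preimage of the lens over $J$, obtaining differentials $\Psi$ on the successive lenses. At each step, $\int(|\Psi|+|\Phi-\Psi|-|\Phi|)$ grows by at most the loss plus $2\int|\nabla\Phi|$ on the next lens. The lenses are disjoint, so in the limit this integral vanishes on compact sets off $\mathbb R$. A holomorphic function with non-negative values is constant. Hence
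$$\Phi_j=a\,F^*\Phi_l,\qquad a\ge0.\tag{4.5}$$
By real symmetry, $a$ is the same on both halves of the lens.

So if $j$ is live, then $l$ is live. Moreover, *$\Phi_l$ extends holomorphically across the image of the far side part of $J$*, because this part has non-real preimages near $c_j$. From now on $j$ is live.

*Step 1.* By $(*)$ and evenness, the far side part of a visible $J$ is never mapped over $c_l$. Thus a visible $J$ meeting the far side contains $v_j$, and its far side part is mapped outwards from the point $x=F(0)$.

*Step 2: gates through live indices have bounded length.* Otherwise the limiting composition has a parabolic point. By Step 1, each outer lap of the cycle reaches the next critical point. Then the composition has a second fixed point, further inside. This point is either critical or has multiplier at least one. A critical fixed point would trap a definite interval, which is incompatible with the niceness of the deeper levels. The other case contradicts the Minimum Principle.

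By (N3), a visible branch from $j$ is therefore a finite composition of visible returns of any level $i'<i$.

*Step 3: if $v_j\in J$, then $\Phi_l$ is holomorphic on $|z|>|x|$.* Continue $L$ along the far side, as a composition of returns of level $i'$. Suppose an intermediate iterate reached a critical point $c_{l'}$. The landing orbit is outside $I^i$ at that moment, so the far side would cover half of $I^i_{l'}$, including $c_{l'}$. This contradicts $(*)$.

So the continuation reaches $\partial I_l^{i'}$. Since $i'$ is arbitrary and $\Phi_l$ is even, the claim follows.

*Step 4: the landing time of $v_j$ is constant for $i\ll0$.* Otherwise, for arbitrarily negative $i$, the landing point lies in some $I^i_l\setminus I^{i+1}_l$, inside a visible landing domain of $I^{i+1}$. Some $l$ occurs infinitely often. By Step 3, $\Phi_l$ is eventually holomorphic across this whole domain. Then (4.5) contradicts $(*)$.

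Consequently $L^{-1}$ is univalent on $\mathbb C$, and $F$ is a quadratic polynomial. For $i\ll0$, only these *quadratic branches* contribute to $\mathrm{In}_i$. At both ends of such a branch, the differential is holomorphic near $\infty$ and is $O(z^{-2})$.

*Step 5.* Consider the sector of the $j$-plane that $f$ maps to the half-plane on the far side of $v_j$. Its part in $D(I_j^i)$ leaves $\mathcal D_i$, except for the points that a quadratic branch maps into $D(I_l^i)$.

Suppose the quadratic branches form a cycle. Comparing orders at $\infty$ in (4.5), we get $|\Phi_j|\asymp|z|^{-2}$ on the cycle. The ratio $|I^i_j|/|I_l^i|^{1/2}$ is unbounded as $i\to-\infty$ for some branch of the cycle. So $\mathrm{Out}_i$ is unbounded, which is false.

Hence each chain of quadratic branches ends at a live index $l$ from which no such branch starts. The whole sector of $l$ has mass at most $\liminf_{i\to-\infty}\mathrm{Out}_i<\infty$. So the differentials along the chain are $O(z^{-3})$. This gives $\mathrm{In}_i\to0$, and then $\mathrm{Out}_i\to0$. Thus $\Phi_l=0$, a contradiction. ∎

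### 4.3. Solving the linearized equation

Fix a small $\epsilon>0$. For $m\le n$ put $\chi_m=\min(1,e^{\epsilon(\ell-m)})$. Let $M$ be a large upper bound for the lengths of the gates. A tangent vector to $\mathcal P_d$ is a real polynomial $w$ of degree at most $d$, with Euclidean norm $|w|$.

**Straightening Lemma.** *Let $\beta$ be a vector field vanishing at $\infty$, such that $\bar\partial\beta=0$ on $T_0$ and*
$$|\bar\partial\beta|\le e^{-\epsilon|k(z)-m|}\theta^{7/4}.$$
*Then there are $w$ and a vector field $\eta$ such that $w(c_j)=\eta(v_j)$ and*
$$\eta\circ f-f'\eta=w-f'\beta\quad\text{on }\mathbb R\setminus I^n,$$
$$|\bar\partial\eta|\le CM^{3/2}\chi_m,\qquad |w|\le CM^{3/2}e^{-\epsilon m}.$$
*The factor $M^{3/2}$ can be omitted if $\omega$ is bounded on the support of $\bar\partial\beta$.*

*Proof.* Put $\mathcal A=\sum_ke^{-\epsilon|k-m|}A_k$. If $\epsilon<\epsilon_0/2$, Lemma 4.2 gives
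$$\mathcal A\le C\int\chi_m\,d\,\mathrm{Loss}+C_\epsilon\int\chi_m|\nabla\Phi|.$$
Sum the first term by parts over the layers. By (4.1) and (4.2), it is at most $C\epsilon\mathcal A+C_\epsilon\int\chi_m|\nabla\Phi|$. We fix $\epsilon$ so small that $C\epsilon<1/2$, and obtain
$$\mathcal A\le C\int\chi_m|\nabla\Phi|.$$

Next, sum $\theta^{7/4}\omega$ over a covering by boxes of $D(I^k)\cap\Lambda_k$, for $k<n$. At relative height $y$ there are $O(y^{-1})$ boxes. Only $O(y^{-1/2})$ of them have $\omega\ne1$, and only when $y\ge c\delta$. So the sum is $O(\delta^{-3/4})=O(M^{3/2})$. The lenses of deeper layers contribute a geometric series, and inside $D(I^n)$ we use that $\Phi$ is holomorphic. Thus
$$\Big|\int\Phi\,\bar\partial\beta\Big|\le CM^{3/2}\mathcal A\le CM^{3/2}\int\chi_m|\nabla\Phi|.$$

By the Hahn–Banach Theorem, there is $\mu$ with $|\mu|\le CM^{3/2}\chi_m$ such that $\mu-f^*\mu-\bar\partial\beta$ annihilates every $\Phi$. Solve $\bar\partial\eta=\mu$, and choose $w$ equal to $\eta\circ f$ at all critical points. Testing with rational $\Phi$ shows that $\eta-(\eta\circ f-w)/f'-\beta$ is affine on $\mathbb R\setminus I^n$. We absorb this affine field into $w$. The bound on $w$ holds because $\chi_m\le Ce^{-\epsilon m}(1+y^{-C\epsilon})$. ∎

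**Corollary 4.3.** *Let $\varphi$ be a smooth function supported in $I_j^m$, of size $|I_j^m|^2$ in the rescaled $C^4$ norm. Then there are $w,\eta$ with the same bounds such that*
$$w=\eta\circ f-f'\eta+\varphi\quad\text{on }\mathbb R\setminus I^n,\qquad w(c_l)=\eta(v_l)+\varphi(c_l).$$

*Proof.* Extend $\varphi$ by its Taylor polynomials, with a cut-off. Let $w_0$ be the polynomial of least degree equal to $\varphi$ at the critical points. Apply the lemma to $\beta=(\varphi-w_0)/f'$ and add $w_0$ to the result. ∎

## 5. Parapuzzle geometry

### 5.1. Parameter norms

Let $K_n$ be the set of real points that never enter $I^n$. As $f$ varies, these points have smooth continuations, by hyperbolicity or by means of $\pi_f$. A dot denotes differentiation in the direction $w$.

The *observables* of depth $n$ are the following functions of $f$:

1. $e^{\epsilon n}$ times the coefficients of $f$;
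2. $e^{\epsilon(n-k)}\log|x-x'|$, where $k\le n$, $x,x'\in K_n\cap\overline{I_j^k}$ and $|x-x'|\ge|I_j^k|/3$;
3. $e^{\epsilon(n-k)}\log|x-x'|$, where $k<n$ and $x,x'$ are consecutive points of the orbit of $\partial I^{k+1}$ in the gate of step $k$.

Put $\|w\|_n=\sup|d\xi(w)|$, over all observables $\xi$ of depth $n$. By definition,
$$\|w\|_k\le e^{-\epsilon(n-k)}\|w\|_n.\tag{5.1}$$

A field solving the linearized conjugacy equation outside $I^n$ equals the velocity on the Julia set part of $K_n$. At a point of $K_n\cap I^k_j$ in a basin, it differs from the velocity by $O(|I_j^k|)$ times the discrepancy in the trap, by the Koebe Principle. Such errors are covered by the observables of type 1, and we will not mention them again.

Let $\psi$ be a smooth cut-off, equal to $0$ on $(1-\tau)I^n$ and to $1$ outside $(1-2\tau/3)I^n$. Define a field $\alpha=\alpha_n$ on $\mathbb R$ as the velocity of $\pi_f$ in the trap, and elsewhere by
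$$\alpha=\psi\,\frac{\alpha\circ f-w}{f'}+(1-\psi)\,\dot c_j .\tag{5.2}$$
By hyperbolicity, iterating (5.2) gives a Weierstrass type series. Its sum is a Zygmund function, equal to the velocity on $K_n$.

Extend $\alpha$ to the upper half-plane by the Möbius invariant formula of [RC], and to the lower one by symmetry:
$$a(z)=\frac{(z-\bar z)^3}{2\pi i}\int_{\mathbb R}\frac{\alpha(s)\,ds}{(s-z)(s-\bar z)^3}.$$
Put $\tilde a=(a\circ f-w)/f'$. We use two auxiliary norms. The first is
$$Z_n=\sup|\bar\partial a|/\chi_n+e^{\epsilon n}\big(|w|+\sup|\alpha|\big).$$
The second, $O_n$, is the least number that bounds the derivatives of the observables of types 1 and 3, and for which
$$|\alpha-\dot c_j|\le O_n\,e^{\epsilon(k-n)}|I_j^k|\quad\text{on }I_j^k,\qquad k\le n .$$
Clearly $\|w\|_n\le CO_n$. Equation (5.2) at $\partial I^n$ shows that $|\alpha(v_j)-\dot v_j|\le CZ_n|I_j^n|^2$.

### 5.2. First derivatives

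**Lemma 5.1.** *Outside $T_0$ and the round discs on $(1-\tau/2)I^n$,*
$$y^{-1}|\tilde a-a|+|D(\tilde a-a)|\le CZ_ne^{\epsilon(k(z)-n)}\theta^{15/8},\qquad |Da|\le CZ_ne^{\epsilon(k(z)-n)}\theta^{-1/8}.$$
*Near the collar, $|\bar\partial a-\psi\,f^*\bar\partial a|\le CZ_n\theta^{1/2}$.*

*Moreover, normalize affinely the domain and range of a landing branch of $I^k$. Then the derivative of its inverse in the direction $w$ is $O(Z_ne^{\epsilon(k-n)})$ on compact subsets of the slit plane.*

*Proof.* The bound on $Da$ follows by summing the oscillations of $\alpha$ over all larger scales. Here we use that $\ell$ is coarsely Lipschitz and $\epsilon$ is small.

Rescale so that $z$ is at distance one from the critical points. Then
$$\frac{(f(s)-f(t))^2}{(s-t)^2f'(s)f'(t)}=1+O(|s-t|^2).$$
So $f$ preserves the kernel of the extension up to a factor $1+O(|s-z|^2)$. Subtract from $\alpha$ its affine approximation at the scale $y$. The resulting error is at most a constant multiple of
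$$Z_ne^{\epsilon(k(z)-n)}\,y^3\int_{|s-z|<c}|s-z|^{-1}y^{-C\epsilon}\log(1/y)\,ds .$$
The affine part and the distant part of the integral contribute $O(y^{3-C\epsilon})$ times the same factor. The derivatives are estimated in the same way. Near the collar, commuting the kernel with $\psi$ costs $O(y^{1-C\epsilon})$.

For the last assertion, add the errors $\tilde a-a$ along the landing orbit. They are summable, as in Lemma 3.2. ∎

If step $n$ has a gate, let $x_0<x_1<\dots$ be the passage of the orbit of $\partial I^{n+1}$ through it, in the normalized coordinate. If there is no gate, put $\dot x_0=0$.

**Lemma 5.2.** *With constants independent of $M$,*
$$Z_n\le C\|w\|_n,\qquad \|w\|_{n+1}\asymp\|w\|_n+|\dot x_0| .$$

*Proof.* We prove three inequalities.

*First: $Z_n\le CO_n$.* Follow the orbit of a point $z$ until it is high, or reaches a region $h\ge H$, or reaches a place where $\alpha$ is prescribed. Sum the errors of Lemma 5.1 by Lemma 3.2(a),(c). We find that $|\bar\partial a(z)|$ is at most its value at the last point $z'$, plus $C(H)\theta_0^{1/4}Z_n\chi_n(z)$.

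If $z'$ is high, or $\alpha$ is prescribed there, that value is $O(O_n\chi_n(z))$. If $h(z')\ge H$, the points $x_i$ below $z'$ have spacing $O(y/H)$. On these points $\alpha$ is Lipschitz, by the observables of type 3. So the value is $O\big((O_n+H^{-1/2}Z_n)\chi_n(z)\big)$. Choose $H$ large and then $\theta_0$ small, and absorb the terms containing $Z_n$.

*Second: $O_{n+1}\le C(O_n+|\dot x_0|)$.* The difference $\alpha_{n+1}-\alpha_n$ satisfies the homogeneous form of (5.2), with a source of size $O(Z_n|I_j^n|)$ on $I^n$. Without a gate, the inequality follows by summing a geometric series, using (N3).

With a gate, normalize $O_n+|\dot x_0|=1$. By Lemma 5.1, $\dot G=\dot\delta+O(x^2)$. Put $X_i=\delta+x_i^2$. The derivative of the passage from $x_0$ to $x_i$ is comparable to $X_i$. Hence
$$\dot x_0=-\dot\delta\,\Sigma+O(N\,O_n),\qquad \Sigma\asymp\sum X_i^{-1}\asymp N^3.\tag{5.3}$$
Therefore $\dot\delta=O(\delta)$ and $\dot G(x_i)=O(X_i)$.

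Summing from the nearer end of the gate gives $\dot x_i=O(X_i^{1/2})$. Then
$$\dot x_{i+1}-\dot x_i=\dot G(x_i)+(G'(x_i)-1)\dot x_i=O(X_i).$$
This bounds the new observables of type 3.

For any other orbit, consider its relative position in $[x_i,x_{i+1}]$. In one step, the velocity of this position changes by a factor $1+O(X_i)$ and a term $O(X_i)$, and $\sum X_i\le C$. So a stay in the gate contributes a bounded amount, and we can sum the geometric series as before.

*Third: $O_n\le C\|w\|_{n+q}$ for a large fixed $q$.* On $K_{n+q}$, the difference between the velocity and $\alpha_n$ satisfies the homogeneous form of (5.2), with source $(1-\psi)(\dot x-\dot c_j)$. This source is bounded by observables, since $c_j$ is the midpoint of $I^n_j$ up to a smooth term of second order.

So the inequality defining $O_n$ holds on $K_{n+q}$ with constant $C\|w\|_{n+q}$. The gaps of $K_{n+q}$ in $I^k$ have relative length $O(\sigma^q)$. Thus $O_n\le C\|w\|_{n+q}+C\sigma^{q/2}Z_n$, and the last term is absorbed.

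Finally $|\dot x_0|\le C\|w\|_{n+1}$. Apply the third inequality at depth $n-q$, and then the second one $q$ times. This gives $O_n\asymp\|w\|_n$. For $n\le q$, start instead from $O_1\le C|w|$. ∎

### 5.3. Second derivatives

Put $M_1=M^{3/2}\log^2M$.

**Lemma 5.3.** *If $\|w\|_n\le1$, there is a curve $f+sw+s^2w_2$ along which all observables of depth $n$ have second derivative $O(M_1)$ at $s=0$. The same holds, on the real line, for the normalized return branches of $I^n$ of definite size.*

*Proof.* Let $\gamma$ be the Cauchy transform of $\bar\partial a\,\partial a$. Put
$$\Delta=\frac{\gamma\circ f-\frac12f''\tilde a^2-w'\tilde a-w_0}{f'}-\gamma ,$$
where $w_0$ is a polynomial to be chosen. Direct differentiation gives
$$\bar\partial\Delta=\bar\partial\tilde a\,\partial\tilde a-\bar\partial a\,\partial a .$$
By Lemma 5.1, this is $O(e^{\epsilon(k(z)-n)}\theta^{7/4})$ wherever that lemma applies.

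At distance $r\asymp|I^n_j|$ from $c_j$ we have $\tilde a=\dot c_j+O(r)$. Also $w'(c_j)=-f''(c_j)\dot c_j$. So for a suitable value $w_0(c_j)=O(e^{-\epsilon n})$, the field $\Delta$ is there a constant plus $O(r)$.

Interpolate $\Delta$ to this constant inside $I^n$, and to zero inside $T$. We use cut-offs whose $\bar\partial$-derivative vanishes to high order on $\mathbb R$. The resulting field $\beta$ satisfies the hypothesis of the Straightening Lemma with $m=n$, up to a constant factor.

Let $\eta,w_1$ be the solution, and put $\Gamma=\gamma+\eta$ and $w_2=w_0+w_1$. Then, on $\mathbb R\setminus(I^n\cup T)$,
$$\Gamma\circ f=f'\Gamma+\tfrac12f''\alpha^2+w'\alpha+w_2 .$$
This is the second order conjugacy equation. So $2\Gamma$ gives the accelerations of the points of $K_n$ along our curve.

The slopes of $\Gamma$ at the scale of $I^k$ are $O(M^{3/2}e^{\epsilon(k-n)})$. A gate contains $O(\log M)$ further scales, which cost at most a factor $\log^2M$. This bounds the observables.

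For the return branches, compose the second order equation along the landing orbit. The remaining terms involve only first derivatives in the parameter, and these are bounded by Lemma 5.1. ∎

**Lemma 5.4.** *Let step $n$ have a gate, of any length, and let the earlier gates be shorter than $M$. Then $\dot\delta\ge1/2$ for some $w$ with $\|w\|_n\le C\log M$.*

*Proof.* Choose $\varphi$ supported in $I^n$ and constant near the gate, such that adding it to $f$ raises $G(0)$ at unit speed. Apply Corollary 4.3 to the nest of depth $n+1$. No factor $M^{3/2}$ occurs. So $\|w\|_n\le C\log M$, where the logarithm comes from the observables of type 3. Since $G'(0)=1$,
$$\dot\delta=1+\eta(\delta)-\eta(0)=1+O(\delta\log(1/\delta)).\qquad∎$$

### 5.4. Distortion of volume

Let $B_n(f,r)$ be the ball of radius $rM^{-7/4}$ in the path metric defined by $\|\cdot\|_n$. These balls are our parapuzzle pieces.

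**Theorem 5.5.** *There are $r_1,C>0$, independent of $n$ and $M$, with the following property. Let $f\in E$ have a nest of depth $n$ with gates shorter than $M$. Then the nest persists on $B_n(f,r_1)$. Some $d+1$ observables form a chart on this ball, and in this chart:*

- *$\|\cdot\|_n$ is comparable to the Euclidean norm;*
- *all observables have Hessian at most $CM_1$;*
- *the density of the Lebesgue measure of $\mathcal P_d$ varies by a factor of at most $C$.*

*Proof.* Along a path of length $r$, the flow of the fields $\alpha_n$ is a quasisymmetric conjugacy outside $(1-2\tau/3)I^n$. At the scale of $I^k$ it is $O(re^{\epsilon(k-n)})$-close to an affine map. By Lemma 5.1 the landing branches change by as little. So the nest persists.

Choose $d+1$ observables $\xi^n$ whose Jacobian at $f$ is at least half the supremum. By Cramer's rule, the differential of any observable is a bounded combination of theirs. By Lemma 5.3, its Hessian in these coordinates is $O(M_1)$. This remains true as long as the first derivatives stay bounded, hence on a ball of radius $c/M_1$. The first two assertions follow.

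For the third, fix a point of the ball and choose such coordinates $\xi^k$ at it for all $k\le n$. The Jacobian of $\xi^n$ is the product of that of $\xi^1$ and the transition Jacobians $\mathcal J_k=\det(\partial\xi^{k+1}/\partial\xi^k)$. We claim that
$$|d\log\mathcal J_k(w)|\le CM^{7/4}\|w\|_{k+1}.\tag{5.4}$$
Without a gate, the transition and its inverse have bounded derivative by Lemma 5.2. Its second derivative is $O(M_1)$, so (5.4) follows.

With a gate, Lemma 5.2 shows that the transition is, up to changes of the kind just treated, the replacement of one coordinate by $x_0$. The corresponding Jacobian is $\partial_ex_0$, where $e$ is a coordinate vector with $|\partial_ex_0|\asymp\|dx_0\|_k$. No replacement is needed if this norm is less than one. Otherwise, (5.3) and Lemma 5.4 give
$$|\partial_ex_0|\ge cN^3/\log^2M.$$

Let $\|w\|_{k+1}\le1$. Then $\partial_wx_i=O(1)$ and $\partial_ex_i=O(N^3X_i)$. Differentiate $x_{i+1}=G(x_i)$ twice and sum over the passage:
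$$|\partial_w\partial_ex_0|\le C\sum_i\frac{M_1+N^3X_i}{X_i}\le C(M_1+N)N^3 .$$
This proves (5.4).

By (5.1), the sum of the bounds (5.4) over $k$ is $O(M^{7/4}\|w\|_n)$. Integrating over the ball completes the proof. ∎

## 6. Application to the measure problem

### 6.1. Density points

The Lebesgue Density Theorem does not apply to our eccentric balls. We replace it by an argument with random partitions, a device borrowed from [LS].

A *stopping rule* assigns, measurably, a depth $n$ to every nest of every $f\in E$. We require two things. The gates before depth $n$ are shorter than $M$. And if two nests of $f$ agree up to a depth $k\le n$, their values of $n-k+1$ are uniformly comparable.

By (N1), stopping when some $|I^n_j|$ first drops below a number $\rho_j(f)$ satisfies the second requirement.

**Lemma 6.1.** *There is $r_0>0$ with the following property. Take a sequence of stopping rules along which $M$ or the least stopping depth tends to infinity. Then there are maps $f_i\in E$, with nests stopped at depths $n_i$, such that the density of $E$ in $B_{n_i}(f_i,r_0)$ tends to $1$.*

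*Proof.* Measure distances in units of $M^{-7/4}$. We construct nested partitions into *cells*. A cell of depth $k$ carries one nest of depth $k$ and lies in one chart of Theorem 5.5.

To subdivide a cell, take a maximal $r$-separated set of its points in $E$, where $r$ is small and fixed. Around these points draw balls with independent radii, uniform in $[r,2r]$. Assign each point of the cell to the first ball containing it. In each new cell adopt the next step of its center.

If this step has a gate, only the cycle is adopted at first. We then subdivide once more, in the metric $\|w\|_k+|\dot x_0|$, and adopt the number of turns of each new center. The numbers of turns for overlapping balls differ by a bounded amount, so their metrics are comparable.

The balls have bounded overlap. So, given the past, the probability that $f\in E$ lies within distance $t$ of a cut made at depth $k$ is at most $Ct$.

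Let $n$ be the stopping depth of $f$. By (5.1), $B_n(f,r_0)$ lies in the cell of $f$ unless, for some $k\le n$, a cut of depth $k$ passes within $r_0e^{-\epsilon(n-k)}$ of $f$. Before that cut is made, $n-k+1$ is already known up to a bounded factor. So the probability of this event is at most $Cr_0\sum_ie^{-ci}$, which is less than $1/2$ for small $r_0$.

Hence for some outcome, half of $E$ consists of points whose ball lies in their cell. The maximal cells obtained in this way are disjoint and cover half of $E$. Their Euclidean diameters tend to zero along our sequence of rules. Approximating $1_E$ in $L^1$ by continuous functions, we find such cells in which the density of $E$ tends to $1$. By Theorem 5.5, the ball occupies a definite part of its cell. ∎

### 6.2. Gates

**Lemma 6.2.** *For almost every $f\in E$, the lengths of the gates in all its nests are bounded.*

*Proof.* Inverse branches of $f$ contract the hyperbolic metric of $\mathbb C\setminus\mathbb R$, and by a definite factor at high points. So a non-real cycle with multiplier close to $1$ is low. By Lemma 3.2(d), it is the ghost of a gate in *every* nest, and this gate has been passed as soon as the cycle misses $\mathcal D_n$.

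Suppose the lengths are unbounded on a set of positive measure, which we take for $E$. Stop just before the first gate of length at least $M$. By the previous paragraph and (N1), this is a stopping rule.

At the center of the corresponding ball, $\delta=O(M^{-2})$. In the chart, $\delta$ has gradient at least $c/\log M$ by Lemma 5.4, and Hessian $O(M_1)$ by Lemma 5.3. The radius of the ball is $r_0M^{-7/4}$. So for large $M$, $\delta$ is negative on a definite part of the ball. There $G$ has an attracting fixed point, and the map is not in $E$. Letting $M\to\infty$, we contradict Lemma 6.1. ∎

From now on $M$ is fixed on $E$, and constants may depend on it. Then $\|\cdot\|_{n+1}\asymp\|\cdot\|_n$.

In the situation of Lemma 6.1, fix $q$ and let $i$ be large. Every map in $B_{n_i}(f_i,r_0/2)$ is then $o(1)$-close to $E$ in the norm of depth $n_i+q$. So it has a nest of this depth. Also, it has no sink made of boundedly many return branches of definite size, with multiplier bounded away from the unit circle.

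### 6.3. Deep central returns

Put $\lambda_j(k)=|I^k_j|/|\mathcal LI_j^k|$. Clearly $\lambda_j(k+1)\ge c\lambda_j(k)$. Whether $\lambda_j$ is bounded, or tends to infinity, does not depend on the nest. Call a nice interval *deeply nice* if all its return domains are deep inside it.

**Lemma 6.3.** *Let $i$ be large, and let $\lambda_j(k-i)$ be large enough in terms of $i$. Then all return domains of $I_j^k$ are relatively small, and there is a deeply nice symmetric interval between $I_j^{k+p}$ and $I_j^k$.*

*Proof.* Take $1\ll i'\ll i$. By (MK), a return domain of $I_j^{k-i'}$ is deep inside a return domain of $I_j^{k-i}$. The latter is tiny or misses $c_j$. So the return domains of $I_j^{k-i'}$ that meet $I_j^k$ are small relative to $I_j^k$. This gives the first claim.

An endpoint of one of these domains bounds a symmetric interval $Y$ of the required size. By (MK), each return domain of $Y$ is deep inside a return domain of $I_j^{k-i'}$, and that domain lies in $Y$. ∎

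**Lemma 6.4.** *For almost every $f\in E$, each $\lambda_j$ is bounded or tends to infinity.*

*Proof.* Suppose $\liminf\lambda_j\le C$ and $\limsup\lambda_j=\infty$ on $E$. Fix a large $m$, and then a very large $\Lambda$. As $\lambda_j$ descends, it spends $\asymp\log\Lambda$ consecutive levels in $[\sqrt\Lambda,\Lambda]$. This happens infinitely often.

*Finding a deep return.* Suppose the first return time of $c_j$ changes between $I_j^k$ and $I_j^{k+1}$, in the second half of such a stretch. Then $\mathcal LI_j^{k+1}$ is mapped into a return domain of $I_j^k$, which is small by Lemma 6.3. By (MK), $\mathcal LI_j^{k+1}$ is deep inside $\mathcal LI_j^{k-p}$. So $\lambda_j$ gains a factor that tends to infinity with $\Lambda$. Since $\lambda_j\le\Lambda$, this cannot happen every $dm$ levels.

So we find $k$ such that $I_j^k$ and $I_j^{k+m}$ have the same first return time, and their pullback chains contain the same critical points. Label these points cyclically by $l$.

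Pull back $I_j^{k+m/2}$ along the chain. Let $Y_l\ni c_l$ and $\tilde Y_l\ni v_l$ be the resulting intervals, with $Y_j=I_j^{k+m/2}$. Then $\tilde Y_l$ is mapped diffeomorphically onto $Y_{l+1}$, avoiding $\bigcup Y_l$ on the way, and $|\tilde Y_l|\le C|Y_l|^2$. Let $y_l\in\tilde Y_l$ be the preimage of $c_{l+1}$. The numbers
$$t_l=(v_l-y_l)/|\tilde Y_l|$$
are as small as we wish when $m$ is large.

Now consider an arbitrary nest of $f$. Stop when some $|I_l^n|$ first drops below $C|Y_l|$. Since $\lambda_j\le\Lambda$, niceness shows, going around the cycle, that all ratios $|I_l^n|/|Y_l|$ are bounded in terms of $\Lambda$. By (MK), the intervals of the chain that lie in $I^n$ have definite size, again in terms of $\Lambda$. They are disjoint, so the cycle consists of boundedly many return branches of definite size. Apply Lemma 6.1 to these rules.

*Closing the cycle.* At each parameter of the ball choose bumps $\varphi_l$, supported in the middle of $Y_l$, with $\varphi_l(c_l)=y_l-v_l$. Straighten each of them by Corollary 4.3, using a much deeper nest, and add the results. We obtain $w$ and $\eta$ with $\|w\|_n+\sup|\bar\partial\eta|\le C|t|$, where $C$ is independent of $m$ and $\Lambda$.

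Move the parameter along $w$, and transport the intervals by $\eta$. The admissible pairs $(w,\eta)$ form a convex set, so up to arbitrarily small errors they can be chosen continuously. We have $\dot v_l=\eta(v_l)+y_l-v_l$. Up to an arbitrarily small error, $\dot y_l=\eta(y_l)$. Hence
$$\dot t_l=-t_l+O\big(|t|^2\log(1/|t|)\big)$$
until $|t|$ is as small as we please.

The path has length $O(|t(0)|)$, so it stays in the ball if $m$ is large. Along it, the transport is a nearly symmetric conjugacy outside the bumps, so the configuration persists. At the end we have an almost superattracting cycle made of boundedly many definite branches. This contradicts the last remark of §6.2. ∎

### 6.4. Proof of Theorem A

By Lemma 6.4 we may assume that the set $\mathcal S$ of indices with bounded $\lambda_j$, and the bound itself, are constant on $E$. We must show that $\mathcal S$ is empty. Suppose $j\in\mathcal S$.

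*Bounded geometry.* The first entry pullback to $c_j$ of a deeply nice interval is deeply nice. So the orbit of $c_j$ meets no small deeply nice interval. This has three consequences.

- By Lemma 6.3, all critical points in $\omega(c_j)$ belong to $\mathcal S$.
- The point $c_j$ is persistently recurrent, since by (MK) very small children of a fixed interval are deeply nice.
- For the intervals given by the Complex Bounds, all return domains meeting $\omega(c_j)$ have definite size. A tiny one would be deep inside, hence deeply nice by (MK).

Stop at the scale of these intervals and apply Lemma 6.1. By (MK) and disjointness, the box mappings have boundedly many branches. Each is a composition of boundedly many definite return branches of $I^{n_i}$. In the renormalizable case we split the polynomial-like map into its unicritical factors.

Rescale and pass to a limit. By Lemmas 5.1 and 5.3, we obtain a $C^1$ family of real box mappings $F_t:U_t\to V$, where $t$ is near $0$ in the limiting chart. After a slight adjustment of $V$, the boundaries are analytic and $U_t\Subset V$. We regard the components of $V$ as lying in different planes.

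*The family is trivial.* Every $t$ is a limit of parameters in $E$. So all cycles of $F_t$ are repelling, by §2.2 and Lemma 6.2. Also, all its critical points are recurrent under the limiting real return map, since their indices are in $\mathcal S$. In particular, their orbits never hit a periodic point, its symmetric point, or the boundary of a return domain.

Periodic points persist in $t$ and accumulate at each recurrent critical point. So a critical orbit cannot cross a critical point either. Hence the critical itineraries do not depend on $t$. Since cylinders shrink, for small $t$ the critical orbits stay near the postcritical set $P$ of $F=F_0$, and so do not escape.

There is a conjugacy between $F$ and $F_t$ on the boundary with dilatation $O(|t|)$. By the Rigidity Theorem it extends to a conjugacy with the same bound. Differentiating at $t=0$, we see that every tangent vector to the family has the form
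$$\dot F=\zeta\circ F-F'\zeta\tag{6.1}$$
for a vector field $\zeta$ with bounded $\bar\partial\zeta$.

Now let $\beta$ be any real holomorphic function on $\overline U$. Near $P$, the perturbation $\beta$ of $F$ is induced by a smooth perturbation $\varphi$ of $f_i$ supported in $I^{n_i}$. Apply Corollary 4.3 with nests of growing depth, and pass to the limit. We find that on $P$, $\beta$ differs from a tangent vector to the family by an expression of the form (6.1). Thus *every* $\beta$ has the form (6.1) on $P$.

*A transversal direction.* We contradict this by means of the vertical fields of [L2]. Consider functions $\alpha$ in the Hardy space of the exterior of $U$ that vanish at $\infty$. Let $\Pi$ be the projection onto this space that kills functions holomorphic in $U$.

The operator $\alpha\mapsto\Pi(F'\alpha)$ is onto. Its kernel consists of the simple poles at the critical points. The operator $\alpha\mapsto\Pi(\alpha\circ F)$ is compact. So their difference has positive index. Hence there is a real $\alpha\ne0$ such that $\beta=\alpha\circ F-F'\alpha$ extends holomorphically to $U$.

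Let $\zeta$ solve (6.1) for this $\beta$ on $P$. Choose a field $\zeta_0$ with bounded $\bar\partial\zeta_0$, equal to $\zeta$ on $P$ and to $\alpha$ outside $U$. Put $\zeta_{m+1}=(\zeta_m\circ F-\beta)/F'$ on $U$, and $\zeta_{m+1}=\alpha$ elsewhere.

These fields have no poles, they keep their values on $P$, and their $\bar\partial$-derivatives are uniformly bounded. A limit of their averages has invariant $\bar\partial$-derivative supported on the filled Julia set. So this limit is entire. It vanishes at $\infty$, hence $\alpha=0$, a contradiction.

Thus $\lambda_j\to\infty$ for all $j$. Every small symmetric nice interval lies in a comparable $I^k_j$, so Theorem A follows. ∎

### 6.5. Proof of Theorem B

Fix $f\in E$ with $\lambda_j\to\infty$ for all $j$. The following induction is modelled on [BRSS]. We claim that there are $\sigma_1<1$, $k_0$ and $C_0$ such that
$$|f^{-n}A|\le C_0\,\sigma_1^k\,(1+s)^{-2}\quad\text{whenever } A\subset I_j^k,\ \ |A|\le e^{-s}|I_j^k|,\ \ s\ge0,\ \ k\ge k_0.\tag{6.2}$$

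Put $D=2^d$, and let $\sigma$ be such that $|I_j^{k}|\le C\sigma^m|I_j^{k-m}|$. Choose $\sigma_1\in(\sigma^{1/D},1)$. Then choose $m$, $r$ and $k_0$ large, in this order. We argue by induction on $n$, and for fixed $n$ by induction on $k$.

By Lemma 6.3 there is a deeply nice $Y$ with $I_j^{k-m+p}\subset Y\subset I_j^{k-m}$. The components of $f^{-n}Y$ of order less than $d$ contribute to $|f^{-n}A|$ at most
$$C(\sigma^me^{-s})^{1/D}|f^{-n}Y| .$$
This is less than half the bound in (6.2). Here we use the induction on $k$ if $k-m\ge k_0$, and the choice of $C_0$ otherwise.

The chain of any other component passes through a critical pullback $W$ of $Y$ of order exactly $d$. List the pullbacks of order at most $d$ around a given $c_l$ by increasing time. Each is deep inside the previous one, since at the previous time it is mapped into a return domain of $Y$.

In a chain of order $d$ some critical point is repeated. So by (MK), $W$ is deep inside $I^{k-m}$. Hence, if $k_0$ is large, the $i$-th such $W$ around $c_l$ lies in $I_l^{k-m+ri}$. The preimage of $A$ in it has relative measure at most $Ce^{-s/D}$. By the induction on $n$, these components contribute at most
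$$CC_0(1+s)^{-2}\sum_{i\ge1}\sigma_1^{k-m+ri}.$$
For large $r$ this is less than the other half. So (6.2) holds.

Let $X\subset\mathbb R$ be the complement of the basins of $\infty$ and of the attracting cycles. By Mañé's theorem, the points of $X$ that avoid $I^{k_0}$ for $i$ steps have exponentially small measure.

Let $A\subset X$, and split $f^{-n}A$ according to the last visit to $I^{k_0}$, at time $n-i$. By (6.2), the $i$-th part has measure $O((1+i)^{-2})$. For fixed $i$ its measure tends to zero with $|A|$, uniformly in $n$. The same is true for the points that make no visit. So the densities of $f^n_*(\mathrm{Leb}|X)$ are uniformly integrable.

Lebesgue measure on $X$ has finitely many ergodic components [BL, SV]. On each of them, a weak limit of the averages of these densities gives an ergodic absolutely continuous invariant probability measure. Its basin is completely invariant and has positive length, so it has full measure in that component. Together with the finitely many attracting cycles, these measures account for almost every bounded orbit. ∎
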